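# Classification of almost all hyperbolic Dehn fillings by volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal M$ be an $n$-cusped hyperbolic $3$-manifold. It has about $H^{2n}$ Dehn fillings with coefficients at most $H$. For all but $O(H^{2n-1})$ of them, we determine every hyperbolic $3$-manifold of the same volume. These all arise from a finite set of rational linear maps between holonomy varieties. In particular, at most $6^nn!$ long Dehn fillings of $\mathcal M$ share such a volume, and they are scissors congruent. The classification needs only $O(\log H)$ digits of the volume.

## 1. Introduction

### 1.1. Main results

Hyperbolic $3$-manifolds are orientable, complete and of finite volume. Let $\mathcal M$ have $n$ cusps, each with a chosen meridian and longitude. A *coefficient* is a tuple $x=(x_1,\dots,x_n)$ of primitive vectors $x_k=(p_k,q_k)\in\mathbb Z^2$, and $\mathcal M_x$ is the corresponding Dehn filling. We put $|x|=\max_k|x_k|$. An entry $\infty$ denotes an unfilled cusp.

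Our starting point is the following classical theorem [Th, Gr, BeP].

**Theorem 1.1 (Jørgensen, Thurston).**

1. *If every $|x_k|$ is large, then $\mathcal M_x$ is hyperbolic. Hyperbolic Dehn filling strictly decreases volume.*
2. *Only finitely many hyperbolic $3$-manifolds have a given volume.*
3. *Given $w,R>0$, there is $\epsilon>0$ such that every hyperbolic $3$-manifold with volume in $(w-\epsilon,w)$ has the form $\mathcal M'_{x'}$, where $\operatorname{vol}\mathcal M'=w$ and $R\le|x'_l|\le\infty$ for all $l$.*

The theorem does not say which manifolds share a volume. Jeon [J2] raised the following question.

**Question 1.2.** Can the Dehn fillings of $\mathcal M$ be classified by volume? If $\operatorname{vol}\mathcal M_x=\operatorname{vol}\mathcal M_{x'}$, how are $x$ and $x'$ related?

For one cusp, Jeon conjectured that $x$ and $x'$ differ by an element of a finite subgroup of $\mathrm{GL}_2(\mathbb Q)$, and he bounded the number of fillings of a given volume when the cusp shape is quadratic [J1]. For the other cusp shapes, Jeon and Oh obtained the bound $O(|x|^\varepsilon)$. They also classified the long fillings of one cusp by complex volume [JO]. Hodgson and Masai found a sparse sequence of fillings of the figure eight knot complement that are determined by their volumes [HM]. For two cusps, Jeon classified long fillings by the pseudo complex volume, an approximation to the complex volume built from the core geodesics [J2].

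We answer Question 1.2 for the ordinary volume, for any number of cusps, and for almost all coefficients. We also compare $\mathcal M_x$ with all hyperbolic $3$-manifolds, not only with fillings of $\mathcal M$.

Let $\log\mathcal X$ be the analytic holonomy variety of $\mathcal M$, with coordinates $\xi_k=(u_k,v_k)$ (see Section 2.1). Primed symbols refer to a second cusped manifold $\mathcal M'$.

**Definition 1.3.** A *symmetry* $\sigma$ from $\mathcal M$ to $\mathcal M'$ consists of a set $I$ of cusps of $\mathcal M'$, a map $\kappa:I\to\{1,\dots,n\}$, and matrices $g_l\in\mathrm{GL}_2(\mathbb Q)$ for $l\in I$, with the following properties.

* **(S1)** $\sum_{\kappa(l)=k}|\det g_l|=1$ for each $k$.
* **(S2)** A neighborhood of $0$ in $\log\mathcal X$ is sent into $\log\mathcal X'$ by the map
$$\xi'_l=\begin{cases}g_l\,\xi_{\kappa(l)}&l\in I,\ \det g_l>0,\\ -g_l\,\overline{\xi_{\kappa(l)}}&l\in I,\ \det g_l<0,\\ 0&l\notin I.\end{cases}$$

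We set $(\sigma x)_l=(g_l^T)^{-1}x_{\kappa(l)}$ for $l\in I$, and $(\sigma x)_l=\infty$ otherwise.

For $n=1$ and $\mathcal M'=\mathcal M$, these are the maps studied in [JO]. Our first main result says that symmetries explain almost every coincidence of volumes.

**Theorem 1.4.** *Let $\mathcal M$ be an $n$-cusped hyperbolic $3$-manifold. Let $\Sigma$ be the set of pairs $(\mathcal M',\sigma)$ such that $\operatorname{vol}\mathcal M'=\operatorname{vol}\mathcal M$ and $\sigma$ is a symmetry from $\mathcal M$ to $\mathcal M'$. Then $\Sigma$ is finite.*

*For every $H\ge1$ there is a set $\mathcal E(H)$ of $O_{\mathcal M}(H^{2n-1})$ coefficients with the following property. If $|x|\le H$ and $x\notin\mathcal E(H)$, then for every hyperbolic $3$-manifold $\mathcal N$ the following are equivalent:*

1. *$\operatorname{vol}\mathcal N=\operatorname{vol}\mathcal M_x$;*
2. *$\mathcal N$ is isometric to $\mathcal M'_{\sigma x}$ for some $(\mathcal M',\sigma)\in\Sigma$ such that the finite entries of $\sigma x$ are primitive integer vectors.*

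Among the fillings of $\mathcal M$ itself, the answer is more explicit. Let $\tau_1,\dots,\tau_n$ be the cusp shapes.

**Theorem 1.5.** *The symmetries from $\mathcal M$ to itself form a group $G$ of order at most $12^nn!$. Let $x$ be as in Theorem 1.4, and let $x'$ be a coefficient whose entries exceed a constant depending only on $\mathcal M$. Then*
$$\operatorname{vol}\mathcal M_{x'}=\operatorname{vol}\mathcal M_x\iff x'\in Gx.$$
*This holds for at most $6^nn!$ tuples of slopes. If the $2n$ subfields $\mathbb Q(\tau_k),\mathbb Q(\bar\tau_k)$ of $\mathbb C$ are distinct, it holds only when $x'_k=\pm x_k$ for all $k$.*

In particular, the fillings with $|x|\le H$ have $\asymp H^{2n}$ distinct volumes. The classification is stable under a polynomially small error.

**Theorem 1.6.** *There is $K=K(\mathcal M)$ with the following property. If $x$ is as in Theorem 1.4 and*
$$|\operatorname{vol}\mathcal N-\operatorname{vol}\mathcal M_x|\le H^{-K},$$
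*then $\mathcal N$ is one of the manifolds in Theorem 1.4(2) or a Dehn filling of one of them. Likewise, the equality of volumes in Theorem 1.5 may be replaced by agreement up to $H^{-K}$.*

We do not prove Jeon's conjecture in its exact form, which allows no exceptions. The constant $K$ and the implied constant in Theorem 1.4 are ineffective.

### 1.2. Application

Closed hyperbolic $3$-manifolds have trivial Dehn invariant. The hyperbolic form of Hilbert's third problem therefore predicts that two of them are scissors congruent as soon as their volumes agree. This is closely related to a conjecture of Ramakrishnan (see [Ne]). We confirm the prediction for almost all Dehn fillings of a given manifold.

**Theorem 1.7.** *Let $x,x'$ be as in Theorem 1.5, with $\operatorname{vol}\mathcal M_x=\operatorname{vol}\mathcal M_{x'}$. Then $\mathcal M_x$ and $\mathcal M_{x'}$ are scissors congruent, and their core geodesics have the same lengths up to order.*

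### 1.3. Key idea

Equality of volumes is a transcendental equation, so the Zilber–Pink methods of [J2] do not apply to it. We treat it as an analytic equation in the integers $p_k,q_k$ and follow the pattern of Pila and Zannier [PZ].

First, many integer solutions force an algebraic family of solutions. This is the determinant method of Bombieri and Pila [BoP]. We use it over a non-archimedean field of asymptotic numbers, where it also handles approximate solutions. Approximate solutions cannot be avoided, because some entries of $x'$ may be enormously larger than $x$. Non-archimedean forms of the method appear in [CCL, BK], and approximate solutions are counted in [Ha].

Second, we classify the algebraic families. The holonomy variety is Lagrangian, and the volume is a primitive of the Liouville form on it [NZ]. We combine this with Ax's theorem [Ax] to show that a family of equal volumes lies in a translate of a rational *isotropic* subspace. Positivity of the cusp shapes then forces this subspace to be the graph of a symmetry.

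### 1.4. Outline of the paper

Section 2 collects background. Section 3 produces algebraic families, and Section 4 classifies them. Theorems 1.4–1.6 are proved in Section 5, and Theorem 1.7 in Section 6.

## 2. Background

### 2.1. Holonomy variety

Let $u_k,v_k$ be the logarithmic holonomies of the $k$-th meridian and longitude. Write
$$\xi_k=(u_k,v_k)=a_k+ib_k\quad(a_k,b_k\in\mathbb R^2),\qquad \omega\big((u,v),(u',v')\big)=uv'-vu'.$$
We use the following facts from [Th, NZ]; see also [CCGLS] for (3).

**Theorem 2.1 (Thurston, Neumann–Zagier).** *Near $0$, the deformation space $\log\mathcal X$ is a graph $v_k=u_k(\tau_k+h_k(u))$. Here $\operatorname{Im}\tau_k>0$, and $h_k$ is holomorphic, even in each variable, and zero at $0$. Moreover:*

1. *the matrix $\Psi=(\partial v_k/\partial u_l)$ is symmetric;*
2. *each $e^{v_k}$ is algebraic over $\mathbb Q(e^{u_1},\dots,e^{u_n})$;*
3. *the volume of the deformed structure is $\operatorname{vol}\mathcal M-V$, where $V$ is real analytic and*
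$$dV=\tfrac12\sum_k\omega(a_k,db_k),\qquad V=\tfrac14\sum_k(\operatorname{Im}\tau_k)|u_k|^2+O(|u|^3).$$

These properties persist if some cusps are kept complete by setting $u_k=0$. We then omit those cusps from the notation.

Let $\alpha+i\beta$ and $\alpha^*+i\beta^*$ be tangent vectors to $\log\mathcal X$ at a point near $0$. Suppose the first is nonzero, with $u$-part $\mu$. By (1),
$$\sum_k\omega(\alpha_k,\beta_k)=\bar\mu^T(\operatorname{Im}\Psi)\mu>0,\tag{2.1}$$
$$\sum_k\big(\omega(\alpha_k,\beta_k^*)+\omega(\beta_k,\alpha_k^*)\big)=0.\tag{2.2}$$
By (2.1), each of $a=(a_k)$ and $b=(b_k)$ is a real analytic coordinate system on $\log\mathcal X$.

### 2.2. Dehn filling

We now allow large real vectors $x_k$, and put $e_k=(-q_k,p_k)$. The Dehn filling equation $p_ku_k+q_kv_k=2\pi i$ reads
$$\omega(a_k,e_k)=0,\qquad\omega(b_k,e_k)=2\pi.\tag{2.3}$$
Since $\omega(a_k,b_k)\ne0$, the vector $x_k$ is a rational function of $(a_k,b_k)$. When $x$ is a coefficient, the $k$-th core geodesic has length $\omega(a_k,b_k)/2\pi$ [NZ].

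Put $w_k=1/(p_k+q_k\tau_k)$ and $\theta_k=q_kw_k$, which is bounded. The equation becomes
$$u_k=\frac{2\pi i\,w_k}{1+\theta_kh_k(u)}.\tag{2.4}$$
The right side is a contraction near $0$, so (2.4) has a unique small solution. Denote the resulting point by $\xi(x)$ and the value of $V$ there by $V(x)$. We obtain two estimates:
$$V(x)\asymp\sum_k|x_k|^{-2},\qquad |V(x)-V(\hat x)|\ll\max_{\hat x_k=\infty}|x_k|^{-1}.\tag{2.5}$$
Here $\hat x$ is obtained from $x$ by replacing some entries with $\infty$, that is, by setting those $w_k$ equal to $0$.

Write $h_k=\sum_lu_lh_{kl}$ and $u_k=2\pi i\,w_k\mu_k$. Then (2.4) becomes
$$\mu_k\Big(1+2\pi i\sum_l(\theta_kw_l)\mu_lh_{kl}(u)\Big)=1.$$
Let $y(x)$ be the list of real and imaginary parts of all $w_k$ and $\theta_kw_l$. These are rational functions of $x$, of size $O(1/\min_k|x_k|)$. By the implicit function theorem, *$\xi(x)$ and $V(x)$ are convergent power series in $y(x)$.*

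**Lemma 2.2.** *A symmetry $\sigma$ sends $\xi(x)$ to $\xi'(\sigma x)$, and $V'(\sigma x)=V(x)$, whenever all $|x_k|$ are large. The same holds if the matrices $g_l$ are only assumed to be real.*

*Proof.* Put $k=\kappa(l)$. Then $a'_l=\pm g_la_k$ and $b'_l=g_lb_k$, where the sign is that of $\det g_l$. Thus (2.3) for $x$ implies (2.3) for $\sigma x$. Also $\omega(a'_l,db'_l)=|\det g_l|\,\omega(a_k,db_k)$. So (S1) and Theorem 2.1(3) show that $V'$ pulls back to $V$. ∎

### 2.3. A field of asymptotic numbers

Fix a sequence $H_j\to\infty$ and a nonprincipal ultrafilter on $\mathbb N$. "Almost all $j$" refers to this ultrafilter. A real sequence $(c_j)$ is *moderate* if, for some $C$, we have $|c_j|\le H_j^C$ for almost all $j$. It is *negligible* if, for every $C$, we have $|c_j|\le H_j^{-C}$ for almost all $j$.

The moderate sequences modulo the negligible ones form Robinson's field $\mathbb K\supset\mathbb R$. It is ordered, and it is complete for the non-archimedean absolute value
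$$\|c\|=\lim_j|c_j|^{1/\log H_j}$$
(see [Lu]). Nonzero reals have norm $1$, and the class $\mathbf H$ of $(H_j)$ has norm $e$. A moderate integer sequence either vanishes for almost all $j$ or has norm at least $1$.

A convergent real power series can be evaluated at any point with coordinates of norm less than $1$. By Taylor's formula, this agrees with termwise evaluation on sequences. More generally, we can substitute elements of $\mathbb K[[t]]=\mathbb K[[t_1,\dots,t_d]]$ whose constant terms have norm less than $1$. Analytic identities are preserved.

Call $x\in(\mathbb K^2)^n$ *large* if $\|x_k\|>1$ for all $k$, using the maximum norm. If $x(t)$ has entries in $\mathbb K[[t]]$ and $x(0)$ is large, Section 2.2 defines $a_k(t)$, $b_k(t)$ and $V(x(t))$ over $\mathbb K[[t]]$. We order $\mathbb F=\operatorname{Frac}\mathbb K[[t]]$ so that the $t_i$ are infinitesimal over $\mathbb K$. Then $\Psi$ is infinitesimally close to $\operatorname{diag}(\tau_k)$, so (2.1) and (2.2) hold over $\mathbb F$.

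### 2.4. Ax's theorem

**Theorem 2.3 ([Ax, Theorem 3]).** *Let $F$ be a field of characteristic zero, with derivations $\partial_1,\dots,\partial_d$ and common constant field $C$. Let $f_1,\dots,f_r\in F$ be $\mathbb Q$-linearly independent modulo $C$. Let $z_1,\dots,z_r\in F^*$ satisfy $\partial_iz_j=z_j\partial_if_j$. Then*
$$\operatorname{trdeg}_CC(f_1,\dots,f_r,z_1,\dots,z_r)\ge r+\operatorname{rank}(\partial_if_j).$$

## 3. Preliminary: from integer points to algebraic families

**Proposition 3.1.** *Let $S\subset\mathbb K^r$ consist of classes of integer sequences, with all coordinates of norm at most $e^A$. Let $y=(y_1,\dots,y_s)$ be rational functions defined on $S$, with $\sup_S\|y_i\|<1$. Let $F$ be a convergent real power series with $F(y(z))=0$ for all $z\in S$.*

*Suppose the projection of $S$ to the first $d\ge1$ coordinates is Zariski dense. Then there are $z^0\in S$ and algebraic power series $z(t)\in\mathbb K[[t_1,\dots,t_d]]^r$ such that*
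$$z(0)=z^0,\qquad z_i(t)=z_i^0+t_i\quad(i\le d),\qquad F\big(y(z(t))\big)=0.$$

*Proof.* For small $\eta>0$, put $Y=(\mathbf H^{-A-1}z,\ \mathbf H^\eta y(z))$. On $S$, every coordinate of $Y$ has norm at most some $\theta<1$. The series $F$ becomes an element of the Tate algebra $\mathbb K\langle Y\rangle$. We use the basic theory of these algebras from [Bo, Chapters 2–3].

**Step 1: an irreducible subset.** The ring $\mathbb K\langle Y\rangle$ is Noetherian. Among the subsets of $S$ with dense projection, choose one whose vanishing ideal $\mathfrak p$ is maximal, and call it $S$ again. If a product vanishes on $S$, then one factor vanishes on a subset with dense projection. Hence $\mathfrak p$ is prime, and the Zariski closure $W$ of $S$ is irreducible. Put
$$\mathcal A=\mathbb K\langle Y\rangle/\mathfrak p,\qquad w=\dim W\ge1,\qquad w'=\dim\mathcal A.$$

**Step 2: $w'\ge w$.** By Noether normalization, $\mathcal A$ is a finite module over $\mathbb K\langle s_1,\dots,s_{w'}\rangle$, with generators $f_1,\dots,f_N$. The usual proof uses only substitutions $Y_i\mapsto Y_i+Y_j^c$. So the $s_i$ may be taken to be integer polynomials in $Y$ without constant term, and $\|s_i\|\le\theta$ on $S$.

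By the open mapping theorem, there is $C$ such that every monomial in $z$ of degree at most $D$ has an expansion in $\mathcal A$ of the form
$$\sum_{i,\nu}c_{i\nu}f_is^\nu,\qquad\|c_{i\nu}\|\le Ce^{(A+1)D}.$$
Choose $L\gg D^w$ such monomials that are linearly independent on $W$. Then choose $L$ points of $S$ at which their evaluation determinant $\Delta$ is nonzero. Since $\Delta$ is the class of an integer sequence, $\|\Delta\|\ge1$.

If $w'=0$, then $L\le N$, which fails for large $D$. Otherwise, expand $\Delta$ multilinearly. Only terms involving $L$ distinct pairs $(i,\nu)$ survive, and in each of them $\sum|\nu|\gg L^{1+1/w'}$. Thus, for constants $C',c>0$,
$$1\le\|\Delta\|\le\big(C'e^{(A+1)D}\big)^L\,\theta^{\,cL^{1+1/w'}}.$$
Hence $D^{w/w'}\ll D$, and $w'\ge w$.

**Step 3: the family.** By generic smoothness, there is $z^0\in S$ at which $W$ is smooth over $\mathbb A^d$. The completed local ring $\widehat{\mathcal O}_{W,z^0}$ is a domain of dimension $w$. It surjects onto the completion of $\mathcal A$ at $Y(z^0)$. That completion has dimension $w'$, because $\mathcal A$ is an affinoid domain. By Step 2, the surjection is an isomorphism.

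Since $F\in\mathfrak p$, it follows that $F\circ y$ vanishes on the formal neighborhood of $z^0$ in $W$. Complete $z_1,\dots,z_d$ to étale coordinates at $z^0$, and hold the additional coordinates fixed. This gives $z(t)$. ∎

## 4. Algebraic families of equal volume

### 4.1. Isotropy

Let $x(t)$ and $x'(t)$ be tuples of algebraic power series over $\mathbb K$, with $x(0)$ and $x'(0)$ large. We regard them as filling parameters for $\mathcal M$ and $\mathcal M'$. Assume that the Jacobian of $t\mapsto(x,x')$ has rank $d\ge1$ and that
$$V(x(t))=V'(x'(t)).\tag{4.1}$$

In this subsection, $k$ runs over the $m$ cusps of the two manifolds together, and $a,b\in\mathbb F^{2m}$ collect all the $a_k,b_k$. Put
$$\Omega(\alpha,\beta)=\sum_k\varepsilon_k\,\omega(\alpha_k,\beta_k),$$
where $\varepsilon_k=1$ for the cusps of $\mathcal M$ and $\varepsilon_k=-1$ for those of $\mathcal M'$.

Let $\mathcal L=\bigoplus_k\mathbb Fe_k$. Let $\mathcal T$ be the space of pairs $(\alpha,\beta)$ such that $\alpha+i\beta$ is tangent to $\log\mathcal X\times\log\mathcal X'$ at $a+ib$. Applying (2.1) to each factor gives
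$$\mathcal T\cap(\mathcal L\times\mathcal L)=0.\tag{4.2}$$

Let $A,B\subset\mathbb Q^{2m}$ be the smallest subspaces with $a(t)-a(0)\in A\otimes\mathbb F$ and $b(t)-b(0)\in B\otimes\mathbb F$. We use the same letters for subspaces and their extensions of scalars.

**Lemma 4.1.**

1. *$\Omega(A,B)=0$.*
2. *Over $\mathbb F$, the space $A\times B$ is the direct sum of its intersections with $\mathcal L\times\mathcal L$ and with $\mathcal T$.*

*Proof.* Write $\mathbb K'=\mathbb K(i)$ and $\mathbb F'=\mathbb F(i)$. Let $E$ be the algebraic closure of $\mathbb K'(t,a,b,e^a,e^{ib})$ in $\mathbb F'$, where exponentials are taken coordinatewise. Let $\mathcal D$ be the $\mathbb F'$-space of derivations $E\to\mathbb F'$ that vanish on $\mathbb K'(t)$.

Choose integer linear forms that restrict to bases of the duals of $A$ and $B$, and evaluate them on $a$ and $ib$ respectively. Separating real and imaginary parts shows that the resulting elements are $\mathbb Q$-linearly independent modulo $\mathbb K'$. Their Jacobian has rank $d$, since $(x,x')$ is a rational function of $(a,b)$. Theorem 2.3 gives
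$$\dim\mathcal D=\operatorname{trdeg}_{\mathbb K'}E-d\ge\dim A+\dim B.\tag{4.3}$$

For $D\in\mathcal D$, define two vectors in $A\times B$:
$$P(D)=(Da,Db),\qquad Q(D)=\Big(\frac{De^a}{e^a},\ \frac{De^{ib}}{ie^{ib}}\Big).$$
The derivation $D$ kills the algebraic functions $e_k$. So $P(D)\in\mathcal L\times\mathcal L$ by (2.3).

We claim that $Q(D)\in\mathcal T$. By Theorem 2.1(2), each $e^{v_k}$ is an algebraic power series in the variables $e^{u_l}-1$. The ring of algebraic power series is the henselization of the local ring of affine space, hence a limit of étale algebras [BCR, Chapter 8]. Therefore these series take values in $E$, and the chain rule holds for them under every derivation. This gives
$$\frac{De^{v_k}}{e^{v_k}}=\sum_l\Psi_{kl}\frac{De^{u_l}}{e^{u_l}}$$
for each of the two manifolds. The same argument applies to the conjugate functions. This proves the claim.

If $P(D)=Q(D)$, then both vanish by (4.2), and so $D=0$. Together with (4.3), this shows that
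$$P-Q:\mathcal D\longrightarrow A\times B\quad\text{is bijective}.\tag{4.4}$$
This proves (2) over $\mathbb F'$, and hence over $\mathbb F$.

For (1), let $\partial$ be one of the derivations $\partial/\partial t_i$, and write $a_k=\lambda_ke_k$. Differentiating (2.3) gives $\omega(e_k,\partial b_k)=\omega(b_k,\partial e_k)$. Hence (4.1) and Theorem 2.1(3) give
$$0=\Omega(a,\partial b)=\sum_k\varepsilon_k\lambda_k\,\omega(b_k,\partial e_k).$$
The last expression lies in $E$. Apply $D\in\mathcal D$, which kills $\partial e_k$, and write $Db_k=\nu_ke_k$. We obtain
$$0=\sum_k\varepsilon_k\Big((D\lambda_k)\,\omega(b_k,\partial e_k)+\lambda_k\nu_k\,\omega(e_k,\partial e_k)\Big)=\Omega(Da,\partial b)+\Omega(Db,\partial a).$$
Thus the linear form
$$(\alpha,\beta)\longmapsto\Omega(\alpha,\partial b)+\Omega(\beta,\partial a)$$
vanishes on $P(D)$. It also vanishes on $Q(D)$ by (2.2), because $(\partial a,\partial b)\in\mathcal T$. By (4.4), it vanishes on all of $A\times B$.

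So for each rational $\alpha\in A$, the series $\Omega(\alpha,b(t))$ is constant. By the minimality of $B$, we get $\Omega(\alpha,B)=0$. ∎

### 4.2. Rigidity

We now use primes again for the cusps of $\mathcal M'$. Let $I$ be the set of its cusps that are being filled.

**Proposition 4.2.** *Suppose in addition that $d=2n$ and $x(t)=x(0)+t$. Then $x'(t)=\sigma x(t)$ for a symmetry $\sigma$ with cusp set $I$.*

*Proof.* Let $\pi_1$ be the projection to the coordinates of $\mathcal M$. Both $t\mapsto\pi_1a$ and $t\mapsto\pi_1b$ are formal isomorphisms, because $x$ is a function of either of these coordinate systems. Thus $\pi_1A=\pi_1B=\mathbb Q^{2n}$.

**Step 1: a vector of $A$ or $B$ whose $\pi_1$-part lies in $\pi_1\mathcal L$ lies in $\mathcal L$.** Let $\beta\in B$ be such a vector, over $\mathbb F$. Decompose $(0,\beta)$ by Lemma 4.1(2), and let $(\alpha^*,\beta^*)$ be its component in $\mathcal T$. The $\pi_1$-part of this component vanishes by (4.2). Also $\Omega(\alpha^*,\beta^*)=0$ by Lemma 4.1(1). So (2.1), applied to $\mathcal M'$, gives $(\alpha^*,\beta^*)=0$. The argument for $A$ is the same.

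**Step 2: if $x'_l$ has constant slope, then it is constant.** Write $e'_l=r(t)e^0$ with $e^0\in\mathbb K^2$. By Step 1, the form $\beta\mapsto\omega(\beta_l,e^0)$ on $B$ factors through $\pi_1$. It gives a linear form with coefficients in $\mathbb K$ that vanishes on $\pi_1\mathcal L$. The $p_k,q_k$ are independent variables, so this form is zero. Hence $\omega(b'_l,e^0)=2\pi/r(t)$ is constant.

Call the cusp $l$ *frozen* if $x'_l$ is constant.

**Step 3: the other cusps.** Suppose $l$ is not frozen, so that its slope is nonconstant. If a rational vector in $A$ or $B$ has zero $\pi_1$-part, then its $l$-component is parallel to $e'_l$ by Step 1, and so is zero. Therefore
$$a'_l=\sum_kA_{lk}a_k+d_l,\qquad b'_l=\sum_kB_{lk}b_k+c_l,$$
with rational $2\times2$ matrices $A_{lk},B_{lk}$ and constants $c_l,d_l\in\mathbb K^2$. By Step 1, both $A_{lk}e_k$ and $B_{lk}e_k$ are parallel to $e'_l$.

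Some block is nonzero, since $x'_l$ is not constant. A nonzero block in position $k$ must be invertible, and it expresses the slope of $x'_l$ as a nonconstant function of the slope of $x_k$. So only one position $k=\kappa(l)$ occurs, and the two blocks there are proportional. The constant $d_l$ is parallel to $e'_l$, so it vanishes. Thus
$$a'_l=\alpha_lg_la_{\kappa(l)},\qquad b'_l=\beta_lg_lb_{\kappa(l)}+c_l,\tag{4.5}$$
where $g_l\in\mathrm{GL}_2(\mathbb Q)$, and $\alpha_l,\beta_l\in\mathbb Q$ are not both zero.

**Step 4: no cusp is frozen, and all $c_l$ vanish.** We continue the family to the complete structure of $\mathcal M$. Choose $\rho<1$ that bounds the norms of all $\xi_k(0)$ and $\xi'_l(0)$. Let $\mathcal R$ be the Banach algebra of power series over $\mathbb K(i)$ in variables $\mathbf b=(\mathbf b_1,\dots,\mathbf b_n)$ that converge on $\|\mathbf b\|\le\rho$. On $\log\mathcal X$, the functions $a_k$ and $V$ are convergent real series in the coordinates $b$, so they define elements of $\mathcal R$.

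For $l$ not frozen, (4.5) defines $\xi'_l\in\mathcal R^2$, of norm at most $\rho$. For the frozen cusps, define $u'_l\in\mathcal R$ by solving (2.4) with their constant parameters $w'_l,\theta'_l$. This is possible by the contraction principle, since $\|w'_l\|\le\rho$ and $\|\theta'_l\|\le1$. The solution satisfies $\|u'_l\|=\|w'_l\|\ne0$ at every point.

By uniqueness of the solution of (2.4), substituting $\mathbf b=\pi_1b(t)$ recovers the given family. This substitution is injective on $\mathcal R$. Therefore the identities
$$V'(u')=V,\qquad v'_l=u'_l\big(\tau'_l+h'_l(u')\big)\quad(l\text{ not frozen})\tag{4.6}$$
hold in $\mathcal R$.

Set $\mathbf b=0$. Then $V'(u')=0$. The quadratic part of $V'$ is positive definite, so $u'=0$. This excludes frozen cusps. The second identity in (4.6) then gives $v'=0$ at $\mathbf b=0$, so every $c_l$ is zero.

**Step 5: the symmetry.** All coefficients in (4.5) and (4.6) are now ordinary real or complex numbers. So (4.5) defines a real linear map that sends a neighborhood of $0$ in $\log\mathcal X$ into $\log\mathcal X'$.

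The tangent space of $\log\mathcal X$ at $0$ is given by equations $a_k=J_kb_k$. It is a complex subspace, so $J_k^2=-1$. The same holds for $\mathcal M'$. Linearizing (4.5) gives
$$\alpha_lg_lJ_{\kappa(l)}=\beta_lJ'_lg_l,$$
and hence $\alpha_l^2=\beta_l^2$. Rescale $g_l$ so that $\beta_l=1$ and $\alpha_l=\pm1$. Positivity of $\omega(a'_l,b'_l)$ shows that $\alpha_l$ is the sign of $\det g_l$. This is (S2).

Comparing quadratic parts in $V'(u')=V$ gives (S1). Finally, (2.3) gives $x'=\sigma x$. ∎

### 4.3. Finiteness

**Proposition 4.3.** *There are only finitely many symmetries from $\mathcal M$ to $\mathcal M'$.*

*Proof.* Fix $I$, $\kappa$ and the signs of the $\det g_l$. Each Taylor coefficient of the identities expressing (S2) is a polynomial in the entries of the $g_l$. So the real tuples $(g_l)$ that satisfy (S1) and (S2) form a semialgebraic set.

If this set is infinite, it contains a nonconstant arc $\sigma(t)$ given by algebraic power series. Choose $x^0\in(\mathbb R^2\setminus\{0\})^n$ such that $\sigma(t)x^0$ is nonconstant. Over any field $\mathbb K$ as in Section 2.3, put
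$$x=\mathbf Hx^0,\qquad x'(t)=\sigma(t)x.$$
By Lemma 2.2, this family satisfies (4.1), with $d=1$.

Lemma 4.1(1) gives $\Omega(\partial a,\partial b)=0$. The components belonging to $\mathcal M$ are constant, so (2.1) forces $\partial\xi'=0$. Then $x'(t)$ is constant, a contradiction. ∎

## 5. Proofs of Theorems 1.4–1.6

We first combine Sections 3 and 4.

**Proposition 5.1.** *Fix $\mathcal M$, $\mathcal M'$, a nonempty set $I$ of cusps of $\mathcal M'$, and $A\ge1$. For all sufficiently large integers $K$ and all $H\ge K$, the following holds. Consider the pairs $(x,x')\in(\mathbb Z^2)^n\times(\mathbb Z^2)^I$ such that*
$$H^{1/2}\le|x_k|\le H,\qquad H^{1/3}\le|x'_l|\le H^A,\qquad|V(x)-V'(x')|\le H^{-K},$$
*and $x'\neq\sigma x$ for every symmetry $\sigma$ with cusp set $I$. The points $x$ occurring in these pairs lie on an algebraic hypersurface of degree at most $K$.*

*Proof.* Suppose not. Then there are $K_j\to\infty$ and $H_j\ge K_j$ for which the conclusion fails. Form $\mathbb K$ from $(H_j)$. Let $S$ be the set of classes of sequences $(x^{(j)},x'^{(j)})$ of such pairs. On $S$ we have $V(x)=V'(x')$, and the coordinates of $y(x)$ and $y'(x')$ have norm at most $e^{-1/3}$.

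Fix $D$. For large $j$, the $j$-th set of points $x$ lies on no hypersurface of degree at most $D$. So we can choose points in it at which the monomials of degree at most $D$ have a nonzero evaluation determinant. These determinants are nonzero integers, so their class in $\mathbb K$ is nonzero. As $D$ is arbitrary, the projection of $S$ to the $x$-coordinates is Zariski dense.

Proposition 3.1 gives an algebraic family through a point $(x,x')\in S$, satisfying (4.1). By Proposition 4.2, $x'=\sigma x$ in $\mathbb K$ for some symmetry $\sigma$. After clearing the denominators of $\sigma$, this is an equality between classes of integer sequences. Hence $x'^{(j)}=\sigma x^{(j)}$ for almost all $j$, contrary to the choice of the pairs. ∎

**Proof of Theorems 1.4 and 1.6.** The set $\Sigma$ is finite by Theorem 1.1(2) and Proposition 4.3. We may assume that $H$ is large, since for bounded $H$ we can put every coefficient with $|x|\le H$ into $\mathcal E(H)$.

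Let $\mathcal M'$ range over the cusped manifolds of volume $\operatorname{vol}\mathcal M$, and let $m$ be the largest number of cusps among them. Choose $K(A)\ge A+2$ satisfying Proposition 5.1 for all these $\mathcal M'$ and all $I$. Define
$$A_0=1,\qquad A_{i+1}=K(A_i)+1,\qquad K=A_{m+1}.$$

Let $\mathcal E(H)$ consist of the coefficients with $|x|\le H$ that satisfy one of the following:

* $|x_k|<H^{1/2}$ for some $k$;
* $x$ lies on a hypersurface supplied by Proposition 5.1 for some $\mathcal M'$, some $I$, and some $A\in\{A_0,\dots,A_m\}$.

The first condition holds for $O(H^{2n-1})$ coefficients. So does the second, because it involves boundedly many hypersurfaces of bounded degree.

Let $|x|\le H$ with $x\notin\mathcal E(H)$. By (2.5),
$$H^{-2}\ll V(x)\ll H^{-1}.$$
Suppose $|\operatorname{vol}\mathcal N-\operatorname{vol}\mathcal M_x|\le H^{-K}$. Then $\operatorname{vol}\mathcal N$ is slightly less than $\operatorname{vol}\mathcal M$. By Theorem 1.1(3), $\mathcal N=\mathcal M'_{x'}$ for one of our manifolds $\mathcal M'$, with all $|x'_l|$ large. Thus
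$$|V(x)-V'(x')|\le H^{-K}.\tag{5.1}$$
By (2.5), every $|x'_l|$ is at least $H^{1/3}$.

One of the $m+1$ intervals $(H^{A_i},H^{A_{i+1}}]$, for $0\le i\le m$, contains none of the numbers $|x'_l|$. Fix such an $i$. Let $I$ be the set of $l$ with $|x'_l|\le H^{A_i}$, and obtain $\hat x'$ from $x'$ by replacing the other entries with $\infty$. By (2.5) and (5.1),
$$|V(x)-V'(\hat x')|\le H^{-K}+O(H^{-A_{i+1}})\le H^{-K(A_i)}.$$
The set $I$ is nonempty, because $V(x)\gg H^{-2}$. Since $x\notin\mathcal E(H)$, Proposition 5.1 gives
$$\hat x'=\sigma x\quad\text{for some symmetry }\sigma\text{ with cusp set }I.\tag{5.2}$$
Hence $\mathcal N$ is $\mathcal M'_{\sigma x}$ or a Dehn filling of it. This is the first assertion of Theorem 1.6. The second is proved below, with Theorem 1.5.

By Lemma 2.2, $\operatorname{vol}\mathcal M'_{\sigma x}=\operatorname{vol}\mathcal M_x$. This gives (2) $\Rightarrow$ (1) in Theorem 1.4. Conversely, if $\operatorname{vol}\mathcal N=\operatorname{vol}\mathcal M_x$, then no further cusp can have been filled, by Theorem 1.1(1). ∎

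**Proof of Theorem 1.5.** Let $\mathcal M'=\mathcal M$. By (S1), $\kappa$ is onto. So $I$ contains every cusp, $\kappa$ is a permutation, and $\det g_l=\pm1$. The symmetries are therefore invertible linear maps. They are closed under composition and finite in number, so they form a group $G$.

The subgroup on which $\kappa$ is the identity embeds in a product of $n$ finite subgroups of $\mathrm{GL}_2(\mathbb Q)$, each of order at most $12$. Hence $|G|\le12^nn!$. Since the $h_k$ are even, $G$ contains all $2^n$ sign changes. So an orbit contains at most $6^nn!$ tuples of slopes.

If $x'\in Gx$, the volumes agree by Lemma 2.2. Conversely, suppose that $x'$ has large entries and satisfies (5.1). The argument above gives (5.2), and now $\hat x'=x'$ because $I$ contains every cusp. Thus $x'\in Gx$. This also proves the second assertion of Theorem 1.6.

Finally, $g_l$ sends the line spanned by $(1,\tau_{\kappa(l)})$, or its conjugate, to the line spanned by $(1,\tau_l)$. If the $2n$ fields are distinct, then $\kappa$ is the identity and no conjugation occurs. Moreover $\tau_l$ is not quadratic, so $g_l$ is scalar. Hence $g_l=\pm1$. ∎

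## 6. Equal volume ⟹ scissors congruence

**Proof of Theorem 1.7.** By Theorem 1.5, $x'=\sigma x$ with $\sigma\in G$. Since $\omega(a'_l,b'_l)=\omega(a_{\kappa(l)},b_{\kappa(l)})$, the core lengths agree up to order.

For scissors congruence, we use three standard facts [NZ, NY, DS, Ne].

1. An ideal triangulation of $\mathcal M$, in which flat tetrahedra are allowed, has shapes $z_j(u)\ne0,1$. They are holomorphic near $0$ and algebraic over $\mathbb Q(e^{u_1},\dots,e^{u_n})$. Modulo torsion, $\sum_jz_j\wedge(1-z_j)$ is a fixed rational multiple of $\sum_ke^{u_k}\wedge e^{v_k}$. At the point $\xi(x)$, the sum $\sum_j[z_j]$ is the Bloch invariant $\beta(\mathcal M_x)$.
2. Two closed hyperbolic $3$-manifolds are scissors congruent if their invariants $\beta-\bar\beta$ agree in the rational Bloch group.
3. By Borel's theorem, an element of the rational Bloch group of $\overline{\mathbb Q}$ vanishes if the Bloch–Wigner dilogarithm vanishes on all its Galois conjugates.

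Replace $\bar u$ by an independent variable $\tilde u$, and let $\tilde z_j(\tilde u)$ and $\tilde v(\tilde u)$ be the series with conjugate coefficients. The map in (S2) extends holomorphically to $(u,\tilde u)\mapsto(u',\tilde u')$. Consider
$$Z=\sum_j\Big([z_j(u)]-[\tilde z_j(\tilde u)]-[z_j(u')]+[\tilde z_j(\tilde u')]\Big).$$
For either sign of $\det g_l$, and with $k=\kappa(l)$, we have
$$e^{u'_l}\wedge e^{v'_l}-e^{\tilde u'_l}\wedge e^{\tilde v'_l}=e^{u_k}\wedge e^{v_k}-e^{\tilde u_k}\wedge e^{\tilde v_k}$$
modulo torsion. By fact 1, the image of $Z$ under $[z]\mapsto z\wedge(1-z)$ is torsion.

Let $Y$ be the Zariski closure over $\overline{\mathbb Q}$ of the set of values of the arguments of $Z$, with the points having a coordinate $0$ or $1$ removed. It is irreducible. The differential of the Bloch–Wigner function at $z$ depends only on $z\wedge(1-z)$. Hence its value on $Z$ is constant on the complex points of $Y$, and also on those of each Galois conjugate of $Y$.

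At $u=\tilde u=0$, which gives an algebraic point of $Y$, we have $Z=0$. So all these constants vanish. The Dehn filling point also gives an algebraic point of $Y$, and there
$$Z=(\beta-\bar\beta)(\mathcal M_x)-(\beta-\bar\beta)(\mathcal M_{x'}).$$
This element is zero by fact 3, and fact 2 completes the proof. ∎
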